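# Sharp stability of the Zhong–Yang inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deficit in the Zhong–Yang inequality controls the square of the Gromov–Hausdorff distance to a segment or a circle. The exponent two is optimal. The result holds for the $p$-Laplacian for every $1<p<\infty$, and on every compact $\mathrm{RCD}(K,N)$ space whose diameter is below the Bonnet–Myers bound. On an arbitrary closed manifold it holds with an error linear in the integral Ricci curvature, and this order is also optimal.

## 1. Introduction

For a compact metric measure space $(X,d,\mu)$ of diameter $D>0$ and $1<p<\infty$, let
$$\lambda_p(X)=\inf_{u\ \mathrm{nonconstant}}\frac{\int|\nabla u|^p\,d\mu}{\min_{a\in\mathbb R}\int|u-a|^p\,d\mu}.$$
This is the first nonzero eigenvalue of the $p$-Laplacian. The minimizing $a$ is the *$p$-mean* of $u$. It is zero exactly when $\int\phi(u)\,d\mu=0$, where $\phi(y)=|y|^{p-2}y$.

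A *$\mathrm{CD}(K,N)$ density* on an interval is a continuous function $h$, positive in the interior, such that $g=h^{1/(N-1)}$ satisfies $g''+\frac K{N-1}g\le0$ in distributions. Let $\Lambda_p(K,N,D)$ be the infimum of $\lambda_p(h):=\lambda_p(I,h\,ds)$ over such densities on intervals $I$ of length at most $D$. In particular,
$$\Lambda_p(0,N,D)=(p-1)(\pi_p/D)^p,\qquad \pi_p=\frac{2\pi}{p\sin(\pi/p)}.$$

### Previous results

*The inequality.* Zhong and Yang [ZY] proved $\lambda_2\ge\pi^2/D^2$ when $\mathrm{Ric}\ge0$. The general bound $\lambda_p\ge\Lambda_p(K,N,D)$ is due to Kröger [Kr], Bakry–Qian [BQ], Valtorta [Va], Naber–Valtorta [NV] and, for $\mathrm{RCD}(K,N)$ spaces, Cavalletti–Mondino [CM2].

*Stability.* Hang and Wang [HW] characterized equality in the Zhong–Yang inequality. For planar convex domains they conjectured a remainder quadratic in the width. Amato–Bucur–Fragalà [ABF1, ABF2] proved this for convex domains in $\mathbb R^n$ and all $p$, and Wang–Xu [WX] gave another proof for $n=p=2$.

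For curved spaces, Ketterer–Kitabeppu–Lakzian [KKL] showed that, for $K=0$ and $p=2$, almost equality forces closeness to a segment or a circle. Their proof is by compactness and gives no rate. The quantitative Obata theorem [CMS] concerns the different regime of almost maximal diameter for $K>0$.

*Integral curvature.* Bounds $\lambda_p\ge(1-o(1))\Lambda_p$ under small integral Ricci curvature are known for $p=2$ [RSWZ, RST], and for $p\ge2$, $K=0$ by Seto [Se]. Rose–Wei [RW] treat the Kato condition for $p=2$, $K=0$. Aubry [Au] obtained a linear error for the Lichnerowicz bound.

### New results

Define the *width*
$$w(X)=\min\big\{d_{GH}(X,[0,D]),\ d_{GH}(X,\mathbb R/2D\mathbb Z)\big\}.$$

**Theorem 1.** *Let $1<p,N<\infty$. Let $X$ be a compact $\mathrm{RCD}(K,N)$ space with full support and diameter $D>0$, where $KD^2<(N-1)\pi^2$. Then*
$$\lambda_p(X)\ \ge\ \Lambda_p(K,N,D)+c\,\frac{w(X)^2}{D^{p+2}}.$$
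*The constant $c>0$ depends only on $p$ and, locally uniformly, on $(KD^2,N)$.*

In particular, every compact $n$-manifold with $\mathrm{Ric}\ge0$ and empty or convex boundary satisfies
$$\lambda_2(M)\ge\frac{\pi^2}{D^2}+c_n\frac{w(M)^2}{D^4}.$$
For $n\ge2$, covering $M$ by $CD/w$ balls of radius $Cw$ gives $\mathrm{vol}\,M\le CDw^{n-1}$. Hence also
$$D^2\lambda_2(M)\ge\pi^2+c_n\big(\mathrm{vol}\,M/D^n\big)^{2/(n-1)}.$$
For a convex domain, $w$ is comparable to the second John semi-axis. So Theorem 1 also contains the quantitative Payne–Weinberger inequalities of [ABF1, ABF2], without their explicit constants.

For a closed connected manifold, let $\varrho_K=(K-\mathrm{Ric}_{\min})_+$, where $\mathrm{Ric}_{\min}$ is the least Ricci eigenvalue. Put
$$\mathsf k=\Big\|\int_0^{D^2}e^{t\Delta}\varrho_K\,dt\Big\|_\infty,\qquad \kappa_q=D^2\Big(\frac1{\mathrm{vol}\,M}\int_M\varrho_K^q\Big)^{1/q}.$$

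**Theorem 2.** *Let $M$ be any closed connected $n$-manifold, $n\ge2$. If $1<p<\infty$ and $KD^2<(n-1)\pi^2$, then*
$$D^p\big(\lambda_p(M)-\Lambda_p(K,n,D)\big)\ \ge\ c\,\big(w(M)/D\big)^2-C\,\mathsf k,$$
*where $c,C>0$ depend only on $n,p,KD^2$. For $q>n/2$, the same holds with $\kappa_q$ in place of $\mathsf k$, with $C$ depending also on $q$.*

Section 8 shows that the powers of $w$, $\mathsf k$ and $\kappa_q$ are optimal already for $K=0$. The restriction on $KD^2$ is necessary, as the round sphere shows. The constant $c$ is not explicit, because Lemma 9 uses compactness.

### Method

Let $D=1$ and let $\delta$ be the deficit. As in [CMS], we distribute the deficit over the needles of a needle decomposition. This produces two sets of measure at least $c\delta$ at distance at least $1-C\delta$.

A heat kernel argument at time $\delta$ then finds a ball of radius $\sqrt\delta$ and measure at least $c\sqrt\delta$. An entropy inequality carries this one-dimensional volume bound along a whole needle, up to its endpoints. The shape of $X$ follows.

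Deriving heat kernel lower bounds from the log-Harnack inequality is an idea of F.-Y. Wang [Wa]. Using the pointed Nash entropy in place of volume comes from [HN, Ba].

## 2. Standard tools

In Sections 2–6 we normalize $D=1$ and $\mu(X)=1$. We fix $p$ and a compact set of parameters in $\{(K,N):N>1,\ K<(N-1)\pi^2\}$. Constants $c,C>0$ depend only on these. Fix $K_0>0$ with $K\ge-K_0$ on that set. Write
$$\Lambda=\Lambda_p(K,N,1),\qquad V(x,s)=\mu(B(x,s)),\qquad m(s)=\min(s,1-s).$$
Geodesics are minimizing and have unit speed.

**Volume and Poincaré inequality.** $\mathrm{RCD}(K,N)$ spaces of diameter at most one are uniformly doubling and satisfy a $(1,1)$-Poincaré inequality. In particular $\lambda_p\ge c\,\mathrm{diam}^{-p}$, and $c\le\Lambda\le C$. Apply Bishop–Gromov to an annulus centred at a point at distance at least $1/2$ from $x$. This gives
$$V(x,s)\le Cs.\tag{1}$$

**Heat kernel.** Let $H_t$ be the kernel of $P_t=e^{t\Delta}$, and set
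$$\nu_{x,t}=H_t(x,\cdot)\mu,\qquad \mathcal N_t(x)=\int\log H_t(x,\cdot)\,d\nu_{x,t}.$$
For fixed $t$, the kernel is positive and Lipschitz. By [JLZ], for $t\le3$ and $d=d(x,y)$,
$$H_t(x,y)\ge\frac{c\,e^{-d^2/3t}}{V(x,\sqrt t)},\qquad H_t(x,y)+\sqrt t\,|\nabla_yH_t(x,y)|\le\frac{C\,e^{-d^2/5t}}{V(x,\sqrt t)}.$$
Together with doubling, these bounds give for $t\le1$
$$|\mathcal N_t(x)+\log V(x,\sqrt t)|\le C,\tag{2}$$
$$\int|\nabla\log H_t(x,\cdot)|^2d\nu_{x,t}\le\frac Ct,\qquad \nu_{x,t}\big(X\setminus B(x,s)\big)\le\frac{Ct}{s^2},\tag{3}$$
$$H_t\le CH_\tau\quad\text{for }2t\le\tau\le3t.\tag{4}$$

Put $\vartheta=e^{2K_0t}$. The log-Harnack and local Poincaré inequalities [AGS] imply, for all $x,y$ and Lipschitz $f$,
$$\int\log\frac{H_t(x,\cdot)}{H_t(y,\cdot)}\,d\nu_{x,t}\le\frac{\vartheta\,d(x,y)^2}{4t},\tag{5}$$
$$\mathrm{Var}_{\nu_{x,t}}(f)\le2t\vartheta\int|\nabla f|^2d\nu_{x,t}.\tag{6}$$

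**Eigenfunctions.** On an $\mathrm{RCD}(K,N)$ probability space with diameter at most one and $\lambda_p\le\Lambda+1$, minimizers exist. A minimizer $u$ with $p$-mean zero and $\|u\|_p=1$ solves $-\Delta_pu=\lambda_p\phi(u)$ and satisfies
$$|u|\le C,\qquad |u(x)-u(y)|\le C\,d(x,y)^{c}.\tag{7}$$
This is De Giorgi–Moser theory, which needs only doubling and the Poincaré inequality. Indeed, Moser iteration gives the first bound. Then $u(x)+\tau$ is a quasiminimizer of the $p$-energy on $X\times(-1,1)$, and [KS] gives the second.

**Needle decomposition** [Kl, CM1]. Let $u\in W^{1,p}$ be continuous with $p$-mean zero. Then there are

- a 1-Lipschitz function $b:X\to[0,1]$,
- geodesics $\gamma_\alpha:I_\alpha\to X$, called needles, with $b(\gamma_\alpha(s))=s$,
- $\mathrm{CD}(K,N)$ probability densities $h_\alpha$ on $I_\alpha$,
- a measure $\mathfrak n$ of mass at most one on the index set, and a set $\mathcal T\subset X$,

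such that $u=0$ a.e. outside $\mathcal T$ and, with $\mu_\alpha=(\gamma_\alpha)_\#(h_\alpha ds)$,
$$\mu|_{\mathcal T}=\int\mu_\alpha\,d\mathfrak n(\alpha),\qquad\int\phi(u)\,d\mu_\alpha=0.$$
Moreover, for Lipschitz $\varphi$,
$$\iint|(u\circ\gamma_\alpha)'|^ph_\alpha\,ds\,d\mathfrak n\le\int|\nabla u|^pd\mu,\qquad \langle\nabla b,\nabla\varphi\rangle\circ\gamma_\alpha=(\varphi\circ\gamma_\alpha)'\ \text{ a.e.}\tag{8}$$
The inequality follows by Lipschitz approximation. For the identity, expand $1+\eta(\varphi\circ\gamma_\alpha)'\le|\nabla(b+\eta\varphi)|$ as $\eta\to0^\pm$.

**Densities.** Let $h$ be a $\mathrm{CD}(K,N)$ probability density on $[0,L]$, $L\le1$. Let $Dh$ be the distributional derivative of its extension by zero. We have $-C/(L-s)\le(\log h)'\le C/s$, and $he^{-K_0s^2/2}$ is log-concave. Consequently
$$h\le C/L,\qquad|Dh|(\mathbb R)\le C/L,\qquad h(s')\le Ch(s)\ \text{ for }s'\le s\le L/2.\tag{9}$$
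Every subinterval of length $\ell$ has mass at least $c\ell^N$.

## 3. Heat kernel estimates

**Proposition 3.** *Let $0<t\le1$ and $E\ge0$. Let $A,B\subset X$ have positive measure and $d(A,B)\ge1-Et\ge1/2$. Then some midpoint $z$ of a point of $A$ and a point of $B$ satisfies*
$$V(z,\sqrt t)\ge c\,e^{-E/4}\sqrt{\mu(A)\mu(B)/t}.$$

*Proof.* Let $z$ be a midpoint of $x$ and $y$. Jensen's inequality and two applications of (5) give
$$\log H_{2t}(x,y)=\log\int\frac{H_t(x,\cdot)H_t(y,\cdot)}{H_t(z,\cdot)}\,d\nu_{z,t}\ \ge\ \mathcal N_t(z)-\frac{\vartheta\,d(x,y)^2}{8t}.$$
Let $V_*$ be the supremum of $V(z,\sqrt t)$ over the midpoints in the statement. Since $d\le1$ and $\vartheta\le1+Ct$, (2) gives
$$\langle1_A,P_{2t}1_B\rangle\ge c\,e^{-1/(8t)}\mu(A)\mu(B)/V_*.$$

For an upper bound, use
$$P_{2t}=(8\pi t)^{-1/2}\int_{\mathbb R}e^{-s^2/(8t)}\cos(s\sqrt{-\Delta})\,ds.$$
The operator $\cos(s\sqrt{-\Delta})$ is an $L^2$ contraction. It has propagation speed at most one, a property equivalent to the Davies–Gaffney estimate [CS]. So only $|s|\ge1-Et$ contributes to $\langle1_A,P_{2t}1_B\rangle$. Using $\int_L^\infty e^{-s^2/(8t)}ds\le(4t/L)e^{-L^2/(8t)}$, we get
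$$\langle1_A,P_{2t}1_B\rangle\le C\sqrt t\;e^{E/4}e^{-1/(8t)}\sqrt{\mu(A)\mu(B)}.$$
Comparing the two bounds proves the claim. ∎

**Proposition 4.** *Let $0<t\le1$ and let $f$ be 1-Lipschitz. Let $\gamma:[s_1,s_2]\to X$ be a geodesic along which $f$ has slope one. Put*
$$F=1+|\partial_tP_tf|+|P_tf-f|/t.$$
*Then*
$$\operatorname{osc}(\mathcal N_t\circ\gamma)\le C\int_{s_1}^{s_2}F(\gamma(s))\,ds+C\sqrt{(s_2-s_1)\big(F(\gamma(s_1))+F(\gamma(s_2))\big)}.$$

*Proof.* The map $s\mapsto H_t(\gamma(s),\cdot)$ is Lipschitz into $L^\infty$. It is therefore differentiable in $L^2$ at almost every $s$. Fix such an $s$. Write $x=\gamma(s)$, $\nu=\nu_{x,t}$ and $\psi=\log H_t(x,\cdot)$, and write the derivative as $\xi H_t(x,\cdot)$.

Norms and inner products below are in $L^2(\nu)$, and a bar denotes subtraction of the $\nu$-mean. We have $\int\xi\,d\nu=0$ and
$$\mathcal N':=(\mathcal N_t\circ\gamma)'=\langle\xi,\bar\psi\rangle,\qquad\beta:=(P_tf\circ\gamma)'=\langle\xi,\bar f\rangle.$$

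Apply (5) to the points $\gamma(s+\eta)$ and $\gamma(s)$. Its left side is $\frac12\eta^2\|\xi\|^2+o(\eta^2)$, so $\|\xi\|^2\le\vartheta/(2t)$.

By (6), the quadratic form $Q(g)=2t\vartheta\int|\nabla g|^2d\nu-\|\bar g\|^2$ is nonnegative. Expanding the square and using (3), we find
$$\|2t\xi-\bar f\|^2+Q(f)\le4t(\vartheta-\beta),\qquad\|\bar\psi\|^2+Q(\psi)\le C.$$
Since $\int\nabla f\cdot\nabla\psi\,d\nu=-\partial_tP_tf(x)$, we also have the identity
$$2t\big(\mathcal N'+\vartheta\,\partial_tP_tf(x)\big)=\langle2t\xi-\bar f,\bar\psi\rangle-Q(f,\psi).$$
The Cauchy–Schwarz inequality now yields
$$|\mathcal N'+\vartheta\,\partial_tP_tf(x)|\le C\sqrt{(\vartheta-\beta)/t}.\tag{10}$$

Because $f$ has slope one along $\gamma$,
$$\int_{s_1}^{s_2}(\vartheta-\beta)\,ds=(\vartheta-1)(s_2-s_1)+\big[(f-P_tf)\circ\gamma\big]_{s_1}^{s_2}\le Ct\big(F(\gamma(s_1))+F(\gamma(s_2))\big).$$
Integrate (10) and apply Cauchy–Schwarz in $s$. ∎

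The next corollary recovers a volume comparison of Colding and Naber [CN].

**Corollary 5.** *Let $\gamma:[0,L]\to X$ be a geodesic, $a>0$ and $0<t\le1$. The oscillation of $\mathcal N_t\circ\gamma$ on $[a,L-a]$ is at most $C(a)$.*

*Proof.* Let $\chi(s)=(s^2+a^2)/(2a)$ for $s\le a$ and $\chi(s)=s$ for $s\ge a$. Put $f=\chi(d(\gamma(0),\cdot))$ and $\tilde f=\chi(d(\gamma(L),\cdot))$.

Both are 1-Lipschitz, and both are concave increasing Lipschitz functions of a squared distance. Laplacian comparison [Gi] gives $\Delta f,\Delta\tilde f\le C_a\mu$. Hence $P_\tau f\le f+C_a\tau$, and likewise for $\tilde f$.

Also $f+\tilde f\ge L$ everywhere, with equality at each $z\in\gamma([a,L-a])$. Therefore $|P_\tau f-f|(z)\le C_a\tau$.

The measure $\omega=C_a\mu-\Delta f$ is nonnegative, and $\partial_\tau P_\tau f=C_a-P_\tau\omega$. Thus $\int_0^{3t}P_\tau\omega(z)\,d\tau\le6C_at$, and (4) gives $P_t\omega(z)\le C(a)$. So $F\le C(a)$ on $\gamma([a,L-a])$, and Proposition 4 applies. ∎

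## 4. Almost extremal densities

**Lemma 6.** *There are $C_1,\varepsilon_0>0$ with the following property. Let $h$ be a $\mathrm{CD}(K,N)$ probability density on $I\subset[0,1]$ with $\lambda_p(h)\le\Lambda+\varepsilon$, where $\varepsilon>0$.*

(a) *$|I|\ge1-C_1\varepsilon$.*

(b) *$h\ge c$ on $\{m\ge C_1\varepsilon\}$.*

(c) *The measure $\omega_h=(|Dh|-C_1h\,ds)_+$ satisfies $\omega_h(\mathbb R)\le C(1+\varepsilon)$ and $\int m\,d\omega_h\le C\varepsilon$.*

(d) *Suppose $\varepsilon\le\varepsilon_0$. Let $u\in C(I)$ have $p$-mean zero, $\int|u|^ph=1$ and $\int|u'|^ph\le\Lambda+\varepsilon$. Then within $C_1\varepsilon$ of each endpoint of $I$ there is a point where $|u|\ge c$.*

*Moreover, $\Lambda_p(K,N,1)$ is locally Lipschitz on $\{N>1,\ K<(N-1)\pi^2\}$.*

*Proof.* Put $L=|I|$ and $\lambda=\lambda_p(h)$. Since $\lambda\ge cL^{-p}$, (9) gives $|Dh|(\mathbb R)\le C(1+\varepsilon)$. So (a)–(c) are trivial if $\varepsilon$ is bounded below. Assume $\varepsilon\le1$, so that $L\ge c$, and translate $I$ to $[0,L]$.

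*Comparison with a model.* Let $v$ be a minimizer for $\lambda$, normalized as in (7). We may take $v$ nondecreasing, since replacing $v$ by a primitive of $|v'|$ does not increase the Rayleigh quotient.

By (7), $\int v_+^{p-1}h=\int v_-^{p-1}h\ge c$. Hence $v(L)\ge c$ and $v(0)\le-c$. By (7) again, there is $s_0\ge c$ such that $|v|\ge c$ within distance $s_0$ of both endpoints. Fix a zero $t_0\in[s_0,L-s_0]$ of $v$.

Let $j$ solve $j''+\frac K{N-1}j=0$, with the same value and right derivative at $t_0$ as $g=h^{1/(N-1)}$. Then $|j|,|j'|\le C$ on $[-1,2]$. The Wronskian $j'g-jg'$ is nondecreasing wherever $j>0$. So, with $J=j^{N-1}$, the ratio $R=J/h$ is at least one, nonincreasing on $(0,t_0]$ and nondecreasing on $[t_0,L)$.

For $\tau\ge t_0$, test the eigenvalue equation with $(v-v(\tau))_+$. This gives
$$\int_\tau^L(\lambda v^p-|v'|^p)h=W(\tau):=\lambda v(\tau)\int_\tau^Lv^{p-1}h\ \ge0.$$
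Write $J(s)=h(s)\big(1+\int_{t_0}^sR'\big)$. Tonelli's theorem and $W(t_0)=0$ give
$$G_+:=\int_{t_0}^L(\lambda v^p-|v'|^p)J=\int_{t_0}^LWR'\ \ge0.$$
The same argument gives $G_-\ge0$ for the corresponding integral over $[0,t_0]$.

Let $I'\supset I$ have length at most one, with $j>0$ in its interior. Extend $v$ to $I'$ by constants. Choose $\beta>0$ so that $\tilde v=\beta v_+-v_-$ has $p$-mean zero for $J$ on $I'$. Since $h\le J\le C$, we have $c\le\beta\le C$. Since $J$ is a $\mathrm{CD}(K,N)$ density on $I'$,
$$c\Big(G_++G_-+\int_{I'\setminus I}J\Big)\le\int_{I'}(\lambda|\tilde v|^p-|\tilde v'|^p)J\le(\lambda-\Lambda)\int_{I'}|\tilde v|^pJ\le C\varepsilon.\tag{11}$$
With $I'=I$, the first inequality also shows $\lambda_p(J|_I)\le\lambda$.

*Proof of (a).* If $K\le0$, stretching $h$ to length one gives a $\mathrm{CD}(K,N)$ density. So $\lambda L^p\ge\Lambda$, which gives (a).

If $K>0$, then $j$ is positive and concave on an interval of length $\pi\sqrt{(N-1)/K}\ge1+4\sigma$, where $\sigma\in(0,1]$ is a constant. That interval extends at least $2\sigma$ past one end of $I$. Extend $I$ on that side by $\min(1-L,\sigma)$. Concavity and $\max_Ij\ge1$ give $j\ge\sigma/3$ on the added part. Now (11) gives (a).

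*Proof of (b).* By (a), every $\mathrm{CD}(K,N)$ density on an interval of length at most $1-\ell$ has $\lambda_p\ge\Lambda+c\ell$. Let $u$ satisfy the conditions in (d), and let $a$ be its $p$-mean on $[\ell,L]$. Then
$$1\le\int_0^L|u-a|^ph\le\frac{\Lambda+\varepsilon}{\Lambda+c\ell}+\int_0^\ell|u-a|^ph.$$
Hence, for a suitable $C_0$,
$$\int_0^\ell|u-a|^ph\ge c\ell\qquad\text{for }C_0\varepsilon\le\ell\le L/2.\tag{12}$$
From now on assume that $\varepsilon$ is small. Taking $u=v$ gives $\int_0^\ell h\ge c\ell$, and then $h(\ell)\ge c$ by (9). The other end is symmetric. Together with (a), this proves (b).

*Proof of (c).* On $[s_0,L-s_0]$ we have $|h'|\le Ch$. On $[L-s_0,L-C_0\varepsilon]$, the bounds just proved give $j\ge c$ and $W(\tau)\ge c(L-\tau)$. There $h=J/R$ satisfies $|h'|\le Ch+CR'$, while (11) gives $\int(L-\tau)R'\,d\tau\le C\varepsilon$ over that interval.

On $[L-C_0\varepsilon,L]$ use $|Dh|(\mathbb R)\le C$. The other end is symmetric. Thus $\int\mathrm{dist}(\cdot,\partial I)\,d\omega_h\le C\varepsilon$ if $C_1$ is large. In the original position of $I$, (a) gives $m\le\mathrm{dist}(\cdot,\partial I)+C\varepsilon$. This proves (c).

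*Proof of (d).* Take $\ell=C_0\varepsilon$ and $\eta=\max_{[0,\ell]}|u|$. We may assume $\eta\le1$. The two $p$-mean conditions give
$$\Big|\int_\ell^L\big(\phi(u)-\phi(u-a)\big)h\Big|=\Big|\int_0^\ell\phi(u)h\Big|\le C\ell.$$
The integrand on the left has constant sign, and $\{|u|\le4\}\cap[\ell,L]$ has mass at least $1/2$. So $\min_{|y|\le4}|\phi(y)-\phi(y-a)|\le C\ell$. Therefore $a\to0$ uniformly as $\varepsilon\to0$. But (12) gives $\eta+|a|\ge c$. This proves (d) at the left end, and the right end is symmetric.

*Lipschitz dependence.* Take $h$ with $\varepsilon$ arbitrarily small. By (b) and $|j'|\le C$, we have $c\le j\le C$ on all of $I$. Change $(K,N)$ by a small amount $\eta$ and keep the initial data of $j$. Then $J$ changes by a factor $1+O(\eta)$. So the new value of $\Lambda$ is at most $(1+C\eta)(\Lambda+\varepsilon)$. Let $\varepsilon\to0$, and then exchange the two parameter pairs. ∎

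## 5. Thick needles

Let $X$ be as in Theorem 1. Fix $\delta>0$ with $\lambda_p(X)\le\Lambda+\delta$, and put $r=\sqrt\delta$. We must prove $w(X)\le Cr$. Since $w\le1$, we may assume that $\delta$ is small.

Let $u$ be a normalized minimizer and take its needle decomposition. Put $a_\alpha=\|u\|_{L^p(\mu_\alpha)}\le C$. When $a_\alpha>0$, put
$$\varepsilon_\alpha=a_\alpha^{-p}\int|(u\circ\gamma_\alpha)'|^ph_\alpha\,ds-\Lambda\ \ge0.$$
By (8),
$$\int a_\alpha^p\,d\mathfrak n=1,\qquad\int\varepsilon_\alpha a_\alpha^p\,d\mathfrak n\le\delta.\tag{13}$$

**Lemma 7.** *There is $z\in X$ with $|u(z)|\ge c$ and $V(z,r)\ge cr$.*

*Proof.* By (13), the needles with $\varepsilon_\alpha\le2\delta$ and $a_\alpha^p\ge1/4$ contribute at least $1/4$ to $\int a_\alpha^p\,d\mathfrak n$. So they have $\mathfrak n$-measure at least $c$.

Apply Lemma 6(a), (b), (d) and (7) to these needles. For a small constant $c_1>0$, the sets
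$$A=\{b\le3C_1\delta,\ |u|\ge c_1\},\qquad B=\{b\ge1-3C_1\delta\}$$
then have measure at least $c\delta$. Also $d(A,B)\ge1-6C_1\delta$.

Proposition 3 with $t=\delta$ gives a geodesic from a point $x\in A$ to $B$ whose midpoint satisfies $V(\cdot,r)\ge cr$. Choose $z$ on this geodesic at a small fixed distance from $x$, so that $|u(z)|\ge c_1/2$ by (7). Corollary 5 and (2) give $V(z,r)\ge cr$. ∎

Call a geodesic *$\theta$-thick* if it has length at least $1/2$ and $V(x,r)\ge\theta r$ at each of its points. Corollary 5 alone cannot give thickness, because its constant degenerates at the endpoints. Lemma 6(c) supplies the missing control.

**Proposition 8.** *For every $\eta>0$ there is $\theta>0$ such that the following holds when $\delta\le\delta_0(\eta)$. Suppose $|u(z)|\ge\eta$ and $V(z,r)\ge\eta r$. Then some needle meets $B(z,r)$, has $I_\alpha\supset[r,1-r]$, is $\theta$-thick, and satisfies $|u|\ge\theta$ at both endpoints.*

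*Proof.* Constants in this proof may depend on $\eta$.

*Step 1: many almost extremal needles meet $B(z,r)$.* The function $u$ has a zero on every needle. So if a needle meets $\{|u|\ge\eta'\}$, then (7) gives a subinterval of length $c(\eta')$ on which $|u|\ge\eta'/2$. For such a needle,
$$|I_\alpha|\ge c(\eta'),\qquad a_\alpha\ge c(\eta').\tag{14}$$

Let $S_0=\{\alpha:\mu_\alpha(B(z,r))>0\}$. Since $|u|\ge\eta/2$ on $B(z,r)$, this ball lies in $\mathcal T$ up to a null set. By (14) and (9), $\mu_\alpha(B(z,r))\le Cr$. Hence $\mathfrak n(S_0)\ge c$.

By (13) and (14), $\int_{S_0}\varepsilon_\alpha\,d\mathfrak n\le C\delta$. So there is $S\subset S_0$ with $\mathfrak n(S)\ge c$ on which $\varepsilon_\alpha\le C\delta$. By Lemma 6 and (7), there are constants $\eta_1>0$ and $s_*\in(0,1/2)$ such that every $\alpha\in S$ satisfies
$$I_\alpha\supset[r,1-r],\qquad h_\alpha\ge c\ \text{on }[r,1-r],\qquad|u\circ\gamma_\alpha|\ge\eta_1\ \text{where }m\le s_*.\tag{15}$$

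*Step 2: the Laplacian of $b$.* By (14), every needle meeting $\{|u|\ge\eta_1/2\}$ lies in $S_1=\{a_\alpha\ge c_2\}$, for some constant $c_2>0$. Define
$$\omega=\int_{S_1}(\gamma_\alpha)_\#\omega_{h_\alpha}\,d\mathfrak n.$$
Lemma 6(c) and (13) give
$$\omega(X)\le C,\qquad\int m(b)\,d\omega\le C\delta.\tag{16}$$

Let $|u(x)|\ge\eta_1$ and $0<\tau\le\delta$, and write $H=H_\tau(x,\cdot)$. By (7), there is a $C$-Lipschitz cutoff $0\le\zeta\le1$ that equals one on $B(x,c)$ and is supported in $\{|u|\ge\eta_1/2\}$. Using (8) and integrating by parts on each needle,
$$\Big|\int\nabla b\cdot\nabla(\zeta H)\,d\mu\Big|\le\int_{S_1}\int H\circ\gamma_\alpha\;d|Dh_\alpha|\,d\mathfrak n\le C_1+P_\tau\omega(x).$$
By (3) and Cauchy–Schwarz,
$$\Big|\int\nabla b\cdot\nabla((1-\zeta)H)\,d\mu\Big|\le\int_{X\setminus B(x,c)}(CH+|\nabla H|)\,d\mu\le C.$$
Thus $|\partial_\tau P_\tau b(x)|\le C+P_\tau\omega(x)$.

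Let $F$ be the function of Proposition 4 for $f=b$ and $t=\delta$. We have shown that
$$F\le C+\Omega\quad\text{on }\{|u|\ge\eta_1\},\qquad\text{where }\ \Omega=P_\delta\omega+\frac1\delta\int_0^\delta P_\tau\omega\,d\tau.$$
For $\tau\le\delta$ and $0<s\le1$, symmetry of the kernel, (3) and (16) give
$$\int_{\{m(b)\ge s\}}P_\tau\omega\,d\mu\le\omega\{m(b)\ge s/2\}+\frac{C\tau}{s^2}\,\omega(X)\le\frac{Cr^2}{s^2}.\tag{17}$$
The same bound therefore holds for $\Omega$.

*Step 3: summing over scales.* Consider the scales $s=2^ir\le s_*/4$ with $i\ge1$. For $\alpha\in S$, put
$$G_s(\alpha)=\int_{s/2}^{4s}F(\gamma_\alpha(\tau))\,d\tau.$$
By (15) and (17),
$$\int_SG_s\,d\mathfrak n\le C(s+r^2/s^2).$$

Choose $s_1\in[s/2,s]$ and $s_2\in[2s,4s]$ at which $F\circ\gamma_\alpha\le2G_s/s$. Proposition 4 gives
$$\operatorname{osc}_{[s,2s]}(\mathcal N_\delta\circ\gamma_\alpha)\le C\big(G_s+\sqrt{G_s}\big).$$
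Sum over these scales and integrate over $S$:
$$\int_S\operatorname{osc}_{[2r,s_*/4]}(\mathcal N_\delta\circ\gamma_\alpha)\,d\mathfrak n\le C\sum_s\Big(\sqrt s+\frac rs\Big)\le C.$$

The same estimate holds on $[1-s_*/4,1-2r]$. Since $\mathfrak n(S)\ge c$, both oscillations are at most $C$ for some $\alpha\in S$. Corollary 5 controls the interval $[s_*/4,1-s_*/4]$.

By (2), the volumes $V(\gamma_\alpha(s),r)$ are therefore uniformly comparable for $s\in[2r,1-2r]$. Doubling extends this to all of $I_\alpha$. The needle meets $B(z,r)$, so by doubling all these volumes are at least $cr$. The remaining assertions are in (15). ∎

## 6. Proof of Theorem 1

A *tripod of size $\tau$ at $x$* is a triple of points whose distances from $x$ lie in $[0.9\tau,1.1\tau]$ and whose mutual distances are at least $\tau/2$.

**Lemma 9.** *For each $\theta>0$ there is $R(\theta)\ge1$ such that the following holds for every $\theta$-thick geodesic $\gamma$ and every $\tau\ge R(\theta)r$.*

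(i) *There is no tripod of size $\tau$ at a point of $\gamma$.*

(ii) *Every point at distance exactly $\tau$ from $\gamma$ lies within $2\tau$ of an endpoint of $\gamma$.*

*Proof.* Suppose (i) fails along a sequence $(X_i,\gamma_i,x_i,r_i,\tau_i)$ with $\tau_i/r_i\to\infty$. Note that $\tau_i\le2$. Take a subsegment of $\gamma_i$ of length $\tau_i/4$ that contains $x_i$. Placing disjoint $r_i$-balls along it shows that its $r_i$-neighbourhood has measure at least $\theta\tau_i/8$.

By this and (1), a subsequence of $(X_i,d_i/\tau_i,\mu_i/\tau_i,x_i)$ converges to a pointed finite-dimensional RCD space $Y$. The limit contains a tripod of size one and a geodesic segment of positive measure.

By [MN, KM], the measure of $Y$ is concentrated on the regular sets $\mathcal R_k$, $k\ge1$, and on $\mathcal R_k$ it is absolutely continuous with respect to $\mathcal H^k$. Hence $\mathcal R_1\ne\emptyset$. By [KL], $Y$ is then a line, a half-line, a segment or a circle. None of these contains a tripod. This proves (i).

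For (ii), let $\gamma(s)$ be a nearest point to the given point $z$. If it were at distance at least $\tau$ from both endpoints, then $z,\gamma(s-\tau),\gamma(s+\tau)$ would form a tripod. ∎

Lemma 7 and Proposition 8 give a $\theta$-thick needle $\gamma$. Its endpoints $x_0,y_0$ satisfy $b(x_0)\le r$ and $b(y_0)\ge1-r$. Put $\rho=R(\theta)r$.

If $X$ lies within $10\rho$ of $\gamma$, then $d_{GH}(X,[0,1])\le Cr$, and we are done. Assume otherwise. We show that $X$ is $Cr$-close to the circle.

**A second arc.** Choose $z$ with $d(z,\gamma)=10\rho$. By Lemma 9(ii), it lies within $20\rho$ of an endpoint. Replacing $b$ by $1-b$ if necessary, we may assume that this endpoint is $x_0$.

By (7) and doubling, $|u(z)|\ge c$ and $V(z,r)\ge cr$. So Proposition 8 gives another needle, through a point $x_1\in B(z,r)$. Let $\sigma$ be its part from $x_1$ to its upper endpoint $y_1$. Both $\gamma$ and $\sigma$ are parametrized by $b$.

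The geodesic $\sigma$ is $\theta'$-thick for a constant $\theta'$. Put $\rho'=\max(22\rho,R(\theta')r)\le Cr$. Then
$$d(x_0,x_1)\le\rho',\qquad b(x_1)\le\rho',\qquad b(y_1)\ge1-r,\qquad d(x_1,\gamma)\ge9\rho.$$

**The arcs stay apart.** We claim that $d(\sigma(s'),\gamma)>\rho$ for $s'<1-3\rho$. Otherwise take the first $s'$ at which this distance equals $\rho$. Then $8\rho\le s'<1-3\rho$. But Lemma 9(ii) forces $m(s')\le3\rho$, a contradiction.

It follows from Lemma 9(ii) that every geodesic from $\sigma(s')$ to $\gamma(s)$ contains a point with $m(b)\le3\rho$. (If $s'\ge1-3\rho$, take $\sigma(s')$ itself.) Since $b$ is 1-Lipschitz,
$$d(\gamma(s),\sigma(s'))\ge\min(s+s',\,2-s-s')-6\rho.\tag{18}$$

**The arcs close up.** Take $s=\frac12+4\rho'$ and a geodesic from $\gamma(s)$ to $\sigma(s)$. By (18), it contains a point $e_0$ at distance $\rho'$ from $\gamma$ and a point $e_1$ at distance $\rho'$ from $\sigma$.

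This geodesic avoids $\{b\le3\rho'\}$, since otherwise its length would exceed one. So Lemma 9(ii) gives $d(e_i,y_i)\le2\rho'$, and hence $b(e_i)\ge1-3\rho'$. In whichever order $e_0$ and $e_1$ occur,
$$1\ge2(1-3\rho'-s)+d(e_0,e_1)\ge1-18\rho'+d(y_0,y_1).$$
Thus $d(y_0,y_1)\le18\rho'$.

By this bound, (18) and the triangle inequality, the correspondence $\gamma(s)\mapsto s$, $\sigma(s)\mapsto-s$ into $\mathbb R/2\mathbb Z$ has distortion at most $18\rho'$. Its image is $\rho'$-dense.

**The arcs fill $X$.** Put $\tau=200\rho'$, and suppose that $d(z',\gamma\cup\sigma)=\tau$ for some $z'$. Take a shortest path from $z'$ to $\gamma\cup\sigma$, and apply Lemma 9(ii) to its point at distance $\rho'$ from the end. This gives $\tau\le d(z',e)\le\tau+20\rho'$ for $e=x_0$ or $e=y_0$.

If $e=x_0$, then $z',\gamma(\tau),\sigma(\tau)$ form a tripod of size $\tau$ at $x_0$, by (18). If $e=y_0$, use $\gamma(1-\tau)$ and $\sigma(1-\tau)$ instead. Both cases contradict Lemma 9(i).

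Since $X$ is connected, $\gamma\cup\sigma$ is $\tau$-dense. Therefore $d_{GH}(X,\mathbb R/2\mathbb Z)\le Cr$. Letting $\delta$ decrease to $\lambda_p(X)-\Lambda$ proves Theorem 1. ∎

## 7. Proof of Theorem 2

We use the time change of Carron–Mondello–Tewodrose [CMT], which builds on work of Sturm and Han–Sturm.

Scale so that $D=1$. If $\mathsf k$ is bounded below, the claim holds for large $C$, so assume that $\mathsf k$ is small. By uniform approximation, we may replace $\varrho_K$ by a smooth positive majorant $\varrho$ and compute $\mathsf k$ from $\varrho$.

The semigroup property gives $(1-\Delta)^{-1}\varrho\le\sum_{i\ge0}e^{-i}\mathsf k\le2\mathsf k$. So the Neumann series yields a smooth solution of
$$\varphi=1+\frac1{4\mathsf k}(1-\Delta)^{-1}(\varrho\varphi),\qquad1\le\varphi\le2.$$
The function $f=4\mathsf k\log\varphi$ satisfies
$$0\le f\le4\mathsf k,\qquad-\Delta f\ge\varrho-4\mathsf k+\frac{|\nabla f|^2}{4\mathsf k}.$$

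Let $\bar M=(M,e^{2f}g,e^{2f}\mathrm{vol}_g)$. By the conformal change formulas, its Bakry–Émery tensor of dimension $N>n$ is
$$\overline{\mathrm{Ric}}_N=\mathrm{Ric}-(\Delta f)\,g-\frac{(n-2)(N-2)}{N-n}\,df\otimes df.$$
Choose $N=n+4n^2\mathsf k\le n+1$. The last coefficient is then at most $1/(4\mathsf k)$, so $\overline{\mathrm{Ric}}_N\ge(K-4\mathsf k)g$. Hence $\bar M$ is an $\mathrm{RCD}(K-C\mathsf k,N)$ space. The bounds on $f$ also give
$$|\mathrm{diam}\,\bar M-1|\le C\mathsf k,\qquad|w(\bar M)-w(M)|\le C\mathsf k,\qquad\lambda_p(M)\ge(1-C\mathsf k)\lambda_p(\bar M).$$
Apply Theorem 1 to $\bar M$, and use scaling and the Lipschitz statement of Lemma 6. This proves the first assertion.

For the second, we may assume that $\kappa_q$ is small. Fix $\nu\in(n,2q)$. Gallot's theorem [Ga] then gives $H_t\le Ct^{-\nu/2}$ for $t\le1$, with respect to normalized volume. By Hölder's inequality, $P_t\varrho_K\le Ct^{-\nu/(2q)}\kappa_q$. Integrating in $t$ gives $\mathsf k\le C\kappa_q$. ∎

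## 8. Optimality

Let $K=0$ and $\Lambda=(p-1)\pi_p^p$.

**The power of the width.** The flat torus $\mathbb R/2\mathbb Z\times(\mathbb R/\varepsilon\mathbb Z)^{n-1}$ has $D^2=1+(n-1)\varepsilon^2/4$ and $\lambda_p\le\Lambda$. So $D^p\lambda_p-\Lambda\le C\varepsilon^2$.

It contains an equilateral triangle of side $\varepsilon/4$, whereas small triangles in a segment or circle are degenerate. Thus $w\ge c\varepsilon$. So $w^2$ cannot be replaced by a lower power.

**The power of the curvature term.** Let $h(s)=1+a\cos2\pi s$ with $a>0$ small. On $\mathbb R/2\mathbb Z\times T^{n-1}$ take the metric
$$ds^2+a^4h^{2/(n-1)}g_{\mathrm{flat}}.$$
Then $D\le1+Ca^2$ and $|\mathrm{Ric}|\le Ca$, so $\mathsf k,\kappa_q\le Ca$.

Let $v(s)$ be the first $p$-eigenfunction of the circle, with its maximum at $0$. By symmetry, its $p$-mean for the weight $h$ is zero. On $[0,1/2]$, the function $|v'|^p-\Lambda|v|^p$ is strictly increasing and has integral zero, while $\cos2\pi s$ is strictly decreasing. Therefore
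$$\int(|v'|^p-\Lambda|v|^p)\,h\,ds=-ca$$
for some $c>0$. It follows that $D^p\lambda_p\le\Lambda-c'a$ for small $a$. So the error in Theorem 2 cannot be $o(\mathsf k)$ or $o(\kappa_q)$.
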